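\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\uE}{\underline{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\mean}[1]{\langle#1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Compact orbits and almost periodic solutions of the KdV hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

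\begin{abstract}
We determine all smooth solutions of the KdV hierarchy on the line which are jointly almost periodic in all times. No spectral assumption is made on the initial data. We prove that a bounded solution whose orbit is precompact in the uniform norm is automatically almost periodic. This happens if and only if the initial Schr\"odinger operator is reflectionless, its resolvent set is a regular Widom domain with the Direct Cauchy Theorem, and its gaps have finite moments. Thus every compact invariant set of the hierarchy is a union of Sodin--Yuditskii tori, and any singular spectrum rules out compactness. This applies in particular to large quasiperiodic initial data.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The KdV equation
\begin{equation}\label{kdv}
\partial_t q+\tfrac14\partial_x^3q-\tfrac32q\,\partial_xq=0
\end{equation}
belongs to an infinite family of commuting flows, all of which preserve the spectrum of an associated Schr\"odinger operator \cite{GGKM,La}. In finite dimensions, the Liouville--Arnold theorem says that a compact orbit of such a family is a torus on which the motion is linear. For KdV, invariant tori are classical for finite gap data and for periodic data \cite{MT}. Deift \cite{De1,De2} asked whether almost periodic initial data always evolve almost periodically in time. The expectation behind the question is that all the flows become translations on one compact abelian group; see the discussion in \cite{CKV}. In this paper we find exactly when that is the case, and we show that compactness of the orbit is enough.

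The KdV hierarchy consists of the equations
\begin{equation}\label{kdvn}
\partial_{t_n}q=2\partial_x\hat f_{n+1},\qquad n=0,1,2,\dots
\end{equation}
Here $\hat f_0=1$, and $\hat f_{n+1}$ is the differential polynomial in $q$, without constant term, such that
\[
\partial_x\hat f_{n+1}=-\tfrac14\partial_x^3\hat f_n+q\,\partial_x\hat f_n+\tfrac12(\partial_xq)\hat f_n .
\]
The case $n=1$ is \eqref{kdv}. The case $n=0$ is translation, so we identify $t_0$ with $x$. Let $\R^\infty$ be the group of real sequences $t=(t_0,t_1,\dots)$ with finitely many nonzero terms. A \emph{bounded solution} is a function $q:\R^\infty\to\R$, smooth in every finite set of variables, which solves all the equations \eqref{kdvn} and for which each $\partial_x^jq$ is bounded. Its initial datum $V(x)=q(x,0,0,\dots)$ lies in the Fr\'echet space $C_b^\infty$ of real functions on $\R$ with all derivatives bounded, and determines $q$ (Lemma~\ref{unique}). We write
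\[
V^t(x)=q(t_0+x,t_1,t_2,\dots)
\]
and call $\{V^t\mid t\in\R^\infty\}$ the \emph{orbit} of $V$. In particular $V^x=V(\cdot+x)$ for $x\in\R$. The solution is \emph{almost periodic} if its translates form a precompact set in the uniform norm on $\R^\infty$.

We now introduce the spectral side. For a bounded real potential $W$, let $H_W=-\partial_x^2+W$ on $L^2(\R)$, and let $m_\pm(z;W)$ be the Weyl functions of the two half-lines at $x=0$. The operator is \emph{reflectionless} if
\begin{equation}\label{refl}
m_+(\lambda+i0;W)=-\overline{m_-(\lambda+i0;W)}
\end{equation}
for Lebesgue-a.e.\ $\lambda\in\sigma(H_W)$. The set of reflectionless potentials with spectrum
\[
S=[\uE,\infty)\setminus\bigcup_{j\in J}(E_j^-,E_j^+)
\]
is denoted by $\cR(S)$. The gaps are numbered $1,2,\dots$ in any order.

Suppose that $\Omega=\C\setminus S$ is regular for the Dirichlet problem. Let $g(z,\zeta)$ be its Green function, $z_0=\uE-1$, and $g(z)=g(z,z_0)$. The critical points of $g$ are simple and consist of one point $c_j$ in each gap. One calls $\Omega$ a \emph{Widom domain} if
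\begin{equation}\label{widom}
\sum_{j\in J}g(c_j)<\infty .
\end{equation}
Let $B_\zeta$ be the multivalued analytic function with $|B_\zeta|=e^{-g(\cdot,\zeta)}$ and $B_\zeta(z_0)>0$, and let $\Delta=\prod_jB_{c_j}$. The class $H^p$ consists of the multivalued analytic functions $f$ on $\Omega$ for which $|f|^p$ is single-valued and has a harmonic majorant. We put $\norm f_p^p=\oint|f|^p\,d\omega$, where $\omega$ is harmonic measure at $z_0$ and the integral is over both sides of $S$. The \emph{Direct Cauchy Theorem} (DCT) holds in a Widom domain if
\begin{equation}\label{dct}
F(z_0)=\oint F\,d\omega
\end{equation}
for every single-valued meromorphic $F$ with $\Delta F\in H^1$; see \cite{Ha,SY2}.

\begin{thm}\label{main}
For $V\in C_b^\infty$ and $S=\sigma(H_V)$, the following are equivalent.
\begin{enumerate}[(a)]
\item $V$ is the initial datum of a bounded solution whose orbit is precompact in $L^\infty(\R)$.
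\item $V$ is the initial datum of a bounded solution which is almost periodic.
\item $H_V$ is reflectionless, $\C\setminus S$ is a regular Widom domain with DCT, and
\begin{equation}\label{moments}
\sum_{j\in J}\int_{E_j^-}^{E_j^+}|\lambda|^n\,d\lambda<\infty\qquad\text{for all }n\ge0 .
\end{equation}
\end{enumerate}
In this case the closure of the orbit is $\cR(S)$. The Abel map identifies it with $\T^J$, $\T=\R/\Z$, and makes all the flows linear.
\end{thm}

A \emph{compact invariant set} is a nonempty compact $K\subset C_b^\infty$ such that every $W\in K$ is the initial datum of a bounded solution with orbit in $K$.

\begin{cor}\label{cor:tori}
Every compact invariant set is a disjoint union of tori $\cR(S)$ with $S$ as in Theorem~\ref{main}(c). For each of its elements $W$, the operator $H_W$ has purely absolutely continuous spectrum. A finite-dimensional compact invariant set consists of finite gap potentials.
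\end{cor}

The tori $\cR(S)$ come from the work of Sodin--Yuditskii \cite{SY1,SY2}. Results giving almost periodicity in time have assumed a reflectionless operator with a thick spectrum, or have verified these properties for a class of data. Egorova \cite{Eg} treated certain limit periodic potentials. Binder--Damanik--Goldstein--Luki\'c \cite{BDGL} used Craig-type conditions \cite{Cr}, and Luki\'c--Young \cite{LY} proved uniqueness for the higher flows under conditions of the same kind. Eichinger--VandenBoom--Yuditskii \cite{EVY} proved (c)$\Rightarrow$(b) with a Widom condition for the Martin function, which implies \eqref{widom}. That direction is therefore essentially known, and we include a short argument only to cover \eqref{widom} itself.

The new content of Theorem~\ref{main} is (a)$\Rightarrow$(b) and (a)$\Rightarrow$(c). The closest earlier result in this direction is the dichotomy of Volberg--Yuditskii \cite{VY} and Damanik--Yuditskii \cite{DY}. It starts from a reflectionless operator on a Widom set with rationally independent frequencies, and shows that almost periodicity in $x$ requires DCT. In Theorem~\ref{main} there is no arithmetic hypothesis, and the reflectionless property, regularity and the Widom condition are all conclusions.

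For the single equation \eqref{kdv}, Chapouto--Killip--Vi\c san \cite{CKV} found a bounded solution which loses almost periodicity in $x$. See also the program \cite{DLVY} and the smooth limit periodic counterexamples in \cite{Z2}. Global solutions, not necessarily bounded, exist for all data in $C_b^\infty$ by work of Kotani \cite{K3} and Zhang \cite{Z1}. Our hypotheses concern all the flows together, and we do not claim that (c) is necessary for almost periodicity under \eqref{kdv} alone.

The proof begins with a maximum principle. Minimizing a functional of the diagonal Green's function over a compact invariant set produces a distinguished even potential, which depends only on the Lyapunov exponent. It follows that minimal sets are invariant under Darboux transformations, the operation that McKean \cite{McK} proposed as an addition law on the invariant manifolds of KdV. Darboux transformations at energies close to the spectrum then force the Lyapunov exponent to vanish there. Those at energies in the gaps give equicontinuity of the flows, and finally the Widom condition and DCT.

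We end with an application to the basic quasiperiodic example.

\begin{cor}\label{cor:qp}
Suppose that $\dist(n\alpha,\Z)\ge cn^{-2}$ for some $c>0$ and all $n\ge1$. If $\lambda$ is large enough, then for every $\theta\in\R$ the potential $V(x)=\lambda(\cos2\pi x+\cos2\pi(\alpha x+\theta))$ lies in no compact invariant set. In particular, it does not generate an almost periodic bounded solution of the hierarchy.
\end{cor}

\section{Weyl functions and compact invariant sets}

In this section we collect what we need about Weyl functions and their evolution. For $z\notin\sigma(H_W)$, let $\psi_\pm(\cdot,z)$ be the Weyl solutions at $\pm\infty$, and let $\ell_\pm(z;W)\subset\C^2$ be the line spanned by $(\psi_\pm,\psi_\pm')(0)$. These lines are holomorphic in $z$ and jointly continuous in $(z,W)$. The functions $m_\pm=\pm\psi_\pm'(0)/\psi_\pm(0)$ are Herglotz, and we denote their measures by $\rho_\pm$. With $h=m_++m_-$ and $b=m_+-m_-$, the diagonal Green's function and the Weyl matrix at $x=0$ are
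\[
G=-\frac1h,\qquad M=G\begin{pmatrix}1&b/2\\ b/2&-m_+m_-\end{pmatrix}.
\]
The same objects at the point $x$ are obtained by replacing $W$ with $W^x$. As in \cite{GS}, we put $\xi(\lambda;W)=\frac1\pi\arg G(\lambda+i0;W)\in[0,1]$.

On each ray $\arg z=\mathrm{const}\in(0,2\pi)$, uniformly on bounded subsets of $C_b^\infty$, we have the standard asymptotics \cite{GH,LY}
\begin{equation}\label{asymp}
m_\pm=-\sqrt{-z}+O(|z|^{-1/2}),\qquad 2\sqrt{-z}\,G\sim\sum_{\ell\ge0}\hat f_\ell\,z^{-\ell}.
\end{equation}
Consequently $\rho_\pm$ determines $m_\pm$, and $\xi$ determines $G$. By the Borg--Marchenko theorem, the pair $m_\pm$ determines $W$.

Let $\hat F_n=\sum_{\ell=0}^n\hat f_{n-\ell}z^\ell$. For $c\in\R^\infty$ put
\[
F=\sum_nc_n\hat F_n,\qquad P=\begin{pmatrix}-\frac12\partial_xF&F\\ (q-z)F-\frac12\partial_x^2F&\frac12\partial_xF\end{pmatrix}.
\]
We use the following results of \cite[Section 2]{LY}, which extend \cite{Ry}. Along a bounded solution the spectrum is constant, and on the line $t=sc$ the equation $\partial_s(\psi,\psi')^\top=P(\psi,\psi')^\top$ carries Weyl solutions to Weyl solutions. The resulting Riccati equations for $m_\pm$ give
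\begin{equation}\label{evol}
\partial_s\log G=2P_{11}+Fb,\qquad \partial_sb=2P_{21}-2P_{11}b-\tfrac12F(h^2+b^2).
\end{equation}

The next lemma lets us speak of a flow. For \eqref{kdv} a stronger statement is proved in \cite{CKV}.

\begin{lem}\label{unique}
Two bounded solutions with the same initial datum coincide.
\end{lem}

\begin{proof}
It suffices to treat one time $s=t_n$. Let $X(s,z)$ solve $\partial_sX=PX$, $X(0,z)=1$, at $x=0$. It is entire of finite order in $z$ and has determinant $1$. It maps $(1,\pm m_\pm)^\top$ at time $0$ to $a_\pm(1,\pm m_\pm)^\top$ at time $s$, where by \eqref{evol} and \eqref{asymp}
\[
\log a_\pm=\tfrac12\log G\Big|_0^s\mp\int_0^s\frac{\hat F_n}{2G}=\mp s\,z^n\sqrt{-z}+o(1)
\]
on nonreal rays. Mark the second solution by a tilde. Then $U=\tilde XX^{-1}$ maps $(1,\pm m_\pm)^\top$ to $u_\pm(1,\pm\tilde m_\pm)^\top$, with $u_\pm\to1$. By the Phragm\'en--Lindel\"of principle, an entire function of finite order which tends to $0$ on all nonreal rays vanishes. We apply this in turn to $U_{12}=(u_+-u_-)/h$, to $U_{11}-1=u_+-1$, and to $U_{21}=\tilde m_+-m_+$. Thus $U=1$ and $\tilde m_\pm=m_\pm$.
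\end{proof}

For almost periodic $W$, let $L(z)$ be the Lyapunov exponent and $Z=\{\lambda\in\R\mid L(\lambda)=0\}$. The function $L$ is nonnegative and subharmonic on $\C$, and positive and harmonic off the spectrum. Also $L(\lambda)=\lim_{\epsilon\downarrow0}L(\lambda+i\epsilon)$. If $\mean\cdot$ denotes the mean value in $x$, then $L(z)=-\Re\mean{m_+(z;W^x)}$ for $z\in\C_+$ \cite{JM}. By Kotani theory \cite{K1,K2}, and because the absolutely continuous spectrum is constant on the hull \cite{LS,Re}, \emph{every} almost periodic $W$ has the property
\begin{equation}\label{kotani}
\text{\eqref{refl} holds a.e.\ on }Z,\qquad m_\pm(\lambda+i0)\in\R\text{ a.e.\ on }\R\setminus Z .
\end{equation}

\begin{lem}\label{closure}
Under condition (a) of Theorem~\ref{main}, the closure of the orbit is a compact invariant set on which the spectrum and $L$ are constant. On any compact invariant set, the maps $W\mapsto W^t$ are continuous and all elements are almost periodic in $x$.
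\end{lem}

\begin{proof}
By interpolation the orbit is precompact in $C_b^\infty$. Let $W_i\to W$, with $W_i$ in the orbit or in a compact invariant set. By \eqref{kdvn}, the maps $t\mapsto W_i^t$ are equicontinuous in each finite set of times. A subsequence therefore converges to a bounded solution with datum $W$. This gives invariance, and Lemma~\ref{unique} gives continuity. Almost periodicity in $x$ follows from compactness and translation invariance.

The derivative $\partial_sm_+=\partial_x(P_{11}+Fm_+)$ has mean zero, so $L$ is constant on orbits. Both $L$ on $\C_+$ and the spectrum are continuous under uniform convergence.
\end{proof}

We call $W\in\cR(S)$ \emph{tame} if $\rho_\pm$ have no singular part on $S$. By \eqref{refl}, the restrictions of $\rho_+$ and $\rho_-$ to $S$ are then equal. The following is a form of spectral averaging.

\begin{lem}\label{tame}
If $W\in\cR(S)$, then $W^x$ is tame for a.e.\ $x\in\R$.
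\end{lem}

\begin{proof}
Let $N$ be the null set of $\lambda\in S$ at which $m_+(\lambda+i0;W)$ does not exist as a point of $\C_+$. Transfer matrices at real energies are real, so $N$ is the same for all $W^x$. It carries the singular part of $\rho_+(W^x)$ on $S$. The measure $\int_{x_0}^{x_1}\rho_+(W^x)\,dx$ belongs to the Herglotz function $\log(\psi_+(x_1)/\psi_+(x_0))$. The imaginary part of this function is bounded on bounded subsets of $\C_+$. Indeed, $\arg(\psi_+'+i\psi_+)-\arg\psi_+\in(0,\pi)$, and
\[
\partial_x\log(\psi_+'+i\psi_+)=\frac{W-z+im_+}{m_++i}
\]
is bounded there. Hence the averaged measure is absolutely continuous, and $\rho_+(W^x)$ vanishes on $N$ for a.e.\ $x$. The same argument applies to $\rho_-$.
\end{proof}

\section{A maximum principle for the diagonal Green's function}

We call a potential \emph{extremal} if $\Re G\ge0$ on $\C_+$, or equivalently if $\xi\le\frac12$ a.e. To find one we minimize functionals that involve only a bounded range of energies. On such a range the polynomials $F$ in \eqref{evol} approximate any smooth function.

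\begin{prop}\label{extremal}
Every compact invariant set $K$ contains an extremal potential.
\end{prop}

\begin{proof}
Uniformly on $K$, we have the Herglotz bound $|m_\pm(z)|\le C(1+|z|^2)/\Im z$. Therefore a polynomial $f$ in $z,m_+,m_-$ has distributional boundary values on $\R$. They are attained uniformly in $W\in K$, and so depend continuously on $W$. We write $(\Im f,\phi)$ for the pairing of their imaginary part with a test function.

Fix $r>0$ and a smooth $\phi$ which is positive on $(-r,r)$ and zero elsewhere. The functional
\[
\Phi(W)=\pi\int\phi(\lambda)\xi(\lambda;W)\,d\lambda=(\Im\log G,\phi)
\]
is continuous on $K$. Let $W_r$ be a minimizer. By \eqref{evol} and the uniformity just noted, $\Phi(W_r^{sc})$ is smooth in $s$ and can be differentiated inside the pairing. Each $\hat F_n$ is monic of degree $n$, so we can choose $c$ to make $F$ any given real polynomial at $s=0$.

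The entries of $P$ are real polynomials. Hence the first derivative at $s=0$ gives
\[
0=(\Im(Fb),\phi)=\pi\int F\phi\,d(\rho_+-\rho_-)
\]
for all $F$. Thus $\rho_+=\rho_-$ on $(-r,r)$, and $b$ continues analytically across this interval with real values. The second derivative of $\log G$ is
\[
-\tfrac12F^2h^2+(\text{a polynomial in $z$ and $b$ with real coefficients}).
\]
The imaginary part of the second term vanishes on $(-r,r)$. Its pairing with $\phi$ is zero, because $\phi$ is a $C^\infty$ limit of functions compactly supported in $(-r,r)$. Minimality now gives $(\Im h^2,F^2\phi)\le0$ for all $F$. Given $0\le\phi_1\in C_c^\infty(-r,r)$, approximate $(\phi_1/\phi+\delta)^{1/2}$ by polynomials in $C^\infty[-r,r]$ and let $\delta\downarrow0$. We find that $\Im h^2\le0$ on $(-r,r)$ as a distribution.

Let $W_*$ be a limit point of $W_r$ as $r\to\infty$. For this potential the boundary value of $\Im h^2$ is a nonpositive measure on all of $\R$. Locally, $h^2$ is then the Cauchy transform of a nonpositive measure plus a function which is analytic across $\R$ and real on it. So $\limsup\Im h^2\le0$ at every real point. It follows that the function $v$, equal to $\max(\Im h^2,0)$ on $\C_+$ and to $0$ elsewhere, is subharmonic on $\C$.

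We have $v\le C(1+|z|)^4|\Im z|^{-2}$. The Fefferman--Stein mean value inequality for nonnegative subharmonic functions,
\[
v(z)^{1/4}\le C\int_{|\zeta-z|<1}v(\zeta)^{1/4}\,d^2\zeta,
\]
shows that $v$ grows at most polynomially. By \eqref{asymp}, $h^2=-4z+O(1)$ on nonreal rays, so $v$ is bounded on each of them. By the Phragm\'en--Lindel\"of principle $v$ is bounded, hence $v=0$. Thus $\Im h^2\le0$ on $\C_+$, which means $\Re h\le0$ and $\Re G\ge0$.
\end{proof}

\begin{lem}\label{extunique}
An almost periodic extremal potential in $C_b^\infty$ is even, has purely absolutely continuous spectrum, and obeys $\xi=\frac12\mathbf 1_Z$ a.e. It is uniquely determined by the set $Z$ modulo null sets.
\end{lem}

\begin{proof}
By \eqref{kotani}, $\xi=\frac12$ a.e.\ on $Z$ and $\xi\in\{0,1\}$ a.e.\ off $Z$. This gives $\xi$, and therefore $G$. Each of $G$ and $h$ takes values in a quadrant. After a conformal map to the disk they belong to the Hardy class $H^1$, so their measures are absolutely continuous. Then $\rho_\pm$ are absolutely continuous, and they are equal by \eqref{kotani}. Hence $m_+=m_-=-1/(2G)$, which determines the potential and shows that it is even. The measure of $M=\operatorname{diag}(G,h/4)$ is absolutely continuous.
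\end{proof}

\section{Darboux transformations and the Lyapunov exponent}\label{sec:darboux}

In Sections \ref{sec:darboux}--\ref{sec:widom}, $K$ is a \emph{minimal} compact invariant set, with spectrum $S$ and Lyapunov exponent $L$. Its unique extremal element is denoted by $W_*$. Constants may depend on $K$.

We recall the double commutation method; see \cite{GST,McK}. For $\zeta\in\Omega$ and $W\in K$ let
\[
\psi=\psi_+(\cdot,\zeta),\qquad I(x)=\int_x^\infty|\psi|^2,\qquad p=\frac{|\psi|^2}{I},\qquad \cC_\zeta W=W+2p' .
\]
Since $\Im(\bar\psi\psi')=I\Im\zeta$, and the Weyl lines are holomorphic in $\zeta$, the values of $p$, $\bar\psi\psi'/I$ and $|\psi'|^2/I$ at $x=0$ are continuous on $\Omega\times K$. All derivatives of $p$ are polynomials in these quantities, their conjugates, $\zeta$, $\bar\zeta$, and derivatives of $W$. So $(\zeta,W)\mapsto\cC_\zeta W\in C_b^\infty$ is continuous. From $p=-(\log I)'$ we get Kotani's identity
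\begin{equation}\label{meanp}
\mean p=2L(\zeta).
\end{equation}
If $u$ solves $-u''+Wu=zu$ with $z\neq\zeta$, then
\begin{equation}\label{utilde}
\tilde u=u-\frac{\bar\psi}{I}\,J_u,\qquad J_u=\frac{\psi u'-\psi'u}{z-\zeta},\qquad J_u'=-\psi u,
\end{equation}
solves the same equation for $\cC_\zeta W$. In matrix form, $(z-\zeta)(\tilde u,\tilde u')^\top=T(z)(u,u')^\top$, where
\begin{equation}\label{T}
T(z)=\begin{pmatrix}1&0\\p&1\end{pmatrix}\left(z-\zeta-\frac1I\begin{pmatrix}-\bar\psi\psi'&|\psi|^2\\-|\psi'|^2&\bar\psi'\psi\end{pmatrix}\right).
\end{equation}
The matrix $T(z)$ is real for real $z$ and bounded in $x$, and $\det T(z)=(z-\zeta)(z-\bar\zeta)$. It therefore maps Weyl lines to Weyl lines, and $\cC_\zeta$ preserves $L$.

Suppose that $\mu$ lies in a gap and $\psi_+(0,\mu)=0$. Then $\rho_+(\{\mu\})=\psi'(0)^2/I(0)$, and \eqref{T} at $x=0$ gives
\begin{equation}\label{flip}
m_\pm(z;\cC_\mu W)=m_\pm(z;W)\mp\frac{\rho_+(\{\mu\})}{\mu-z}.
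\end{equation}
Thus $\cC_\mu$ moves the point mass at $\mu$ from $\rho_+$ to $\rho_-$ and does not change $G$. We call this a \emph{flip}.

\begin{lem}\label{invariant}
For $\zeta\in\Omega$, the map $\cC_\zeta$ sends $K$ into $K$ and commutes with the flows.
\end{lem}

\begin{proof}
By continuity we may take $\zeta\notin\R$. We use the Darboux--Crum theorem for the hierarchy \cite{AM,MS}. It says that if $\psi_1,\psi_2$ are eigensolutions evolving by $P$, with nonvanishing Wronskian $w$, then $q-2\partial_x^2\log w$ solves the same equation as $q$. For $\psi_1=\psi$ and $\psi_2=\bar\psi$, the Wronskian is a constant multiple of $I$. Hence $t\mapsto\cC_\zeta(W^t)$ is a bounded solution, and $\cC_\zeta K$ is a minimal compact invariant set with Lyapunov exponent $L$. By Proposition~\ref{extremal} and Lemma~\ref{extunique} it contains $W_*$. Both $K$ and $\cC_\zeta K$ are therefore the closure of the orbit of $W_*$.
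\end{proof}

\begin{prop}\label{zeroL}
We have $L=0$ on $S$. Consequently $K\subset\cR(S)$, the domain $\Omega$ is regular, and \eqref{moments} holds.
\end{prop}

\begin{proof}
Let $\lambda\in\R$ and $L(\lambda)>0$. We show that $\lambda\notin S$. Let $H\subset K$ be the closure of the spatial translates of $W_*$. For $\zeta=\lambda+i\epsilon$ we have $p(x)=p_\epsilon(W^x)$, where
\[
p_\epsilon(W)=\frac{\epsilon}{\Im m_+(\zeta;W)}=\Big(\int\frac{d\rho_+(s)}{|s-\zeta|^2}\Big)^{-1}.
\]
As $\epsilon\downarrow0$, these continuous functions decrease to an upper semicontinuous function $p_0\ge0$ on $H$. By \eqref{meanp}, its Haar integral is $2L(\lambda)>0$.

By Lemma~\ref{invariant}, $\cC_\zeta W_*$ converges uniformly along a sequence $\epsilon\downarrow0$. Along this sequence the $x$-derivative of $p_\epsilon$ converges uniformly on $H$. Hence $p_0(W^x)-p_0(W)$ is continuous on $H$ for each $x$. The oscillation of $p_0$ at a point is thus a translation invariant upper semicontinuous function on $H$, so it is constant. A semicontinuous function has a point of continuity, and we conclude that $p_0$ is continuous.

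There is then an $r$ such that $\int_0^rp_0(W^x)\,dx\ge1$ on $H$. So $I(x+r)\le e^{-1}I(x)$ for all $x\in\R$, $W\in H$ and $\epsilon\in(0,1)$. With $\Psi=(\psi,\psi')$, local estimates for the differential equation give
\[
\norm{\Psi(x)}^2\le CI(x)\le Ce^{-x/r}\int_0^r|\psi|^2\le Ce^{-x/r}\norm{\Psi(0)}^2,\qquad x\ge0 .
\]
The transfer matrices from $0$ to $x$ therefore have norm at least $ce^{x/(2r)}$, uniformly on $H$, and this persists at $\epsilon=0$. Such a cocycle is uniformly hyperbolic, so $\lambda\notin S$ by Johnson's theorem \cite{Jo}.

Now $Z=S$, and \eqref{kotani} gives $K\subset\cR(S)$. By Lemma~\ref{extunique}, the exponential representation of $G(z;W_*)$ reads
\[
\log\Big(2\sqrt{\uE-z}\;G(z;W_*)\Big)=C-\frac12\sum_j\int_{E_j^-}^{E_j^+}\Big(\frac1{\lambda-z}-\frac1{\lambda-z_0}\Big)d\lambda .
\]
By \eqref{asymp}, the left side has a full asymptotic expansion in powers of $1/z$ as $z\to-\infty$. Monotone convergence, applied to one order after another, gives \eqref{moments}.

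By upper semicontinuity $L$ tends to $0$ at every point of $S$, so it is a barrier there. The point $\infty$ is regular by Wiener's criterion, since the gaps have finite total length.
\end{proof}

\section{Equicontinuity of the flows}

In this section we show that the solution through $W_*$ is almost periodic. The idea is that flipping all Dirichlet eigenvalues turns $W_*^t$ into $W_*^{-t}$. A product of flips which is small at one point of $K$ turns out to be small on all of $K$.

If $S$ has no gaps, every element of $K$ is extremal and $K$ is a single point. We assume from now on that $J\ne\emptyset$.

Recall the Dirichlet data of $W\in\cR(S)$. Since $G$ increases in each gap, there is a point $\mu_j\in[E_j^-,E_j^+]$ with $\xi=1$ on $(E_j^-,\mu_j)$ and $\xi=0$ on $(\mu_j,E_j^+)$. If $\mu_j$ is inside the gap, then $\psi_{\sigma_j}(0,\mu_j)=0$ for exactly one sign $\sigma_j$. At the gap edges the two signs are identified. This defines a continuous map $W\mapsto D(W)=(\mu_j,\sigma_j)_{j\in J}$ into a product of circles $\cD(S)$. Let $J_\pm(W)$ be the set of $j$ for which $\mu_j$ is inside the gap and $\sigma_j=\pm$. By compactness and Lemma~\ref{extunique}, for $W\in K$,
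\begin{equation}\label{near}
W\to W_*\quad\iff\quad\mu_j(W)\to E_j^-\text{ for every }j .
\end{equation}

For $k\in J$ put $S_k=S\cap(-\infty,E_k^-]$. Let $\Gamma_k$ be a positively oriented circle which surrounds $S_k$ and passes through the $k$-th gap.

Let $\mu$ lie in a gap, and put $\nu=(-\psi',\psi)^\top$ with $\psi=\psi_+(\cdot,\mu)$ real. By \eqref{utilde}, $\tilde u_1\tilde u_2=u_1u_2+(J_{u_1}J_{u_2}/I)'$ for any two solutions at energy $z$, and their Wronskian is preserved. Taking the two Weyl solutions, we obtain
\begin{equation}\label{Y}
G(z;(\cC_\mu W)^x)-G(z;W^x)=\partial_xY(x,z),\qquad Y(x,z)=\frac{\nu^\top M(z;W^x)\,\nu}{(z-\mu)^2I}.
\end{equation}
The size of $Y$ is measured by
\[
e(x)=\frac{\psi^2+\psi'^2}{(1+|\mu|)^2I}.
\]
Taking the mean of $(\psi\psi'/I)'$ and using $2\psi\psi'/I=p'-p^2$ gives
\[
\mean{\psi'^2/I}=\mean{(\mu-W)p+p^3/2}.
\]
Moreover $p\le C$, because $\psi(x)^2\le C\int_x^{x+1}\psi^2$ uniformly in $\mu\ge\uE$. Together with \eqref{meanp}, this shows that
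\begin{equation}\label{meane}
\mean e\asymp\frac{L(\mu)}{1+|\mu|}
\end{equation}
uniformly in $W\in K$ and in $\mu$. For a finite product $\cC=\cC_{\lambda_1}\cdots\cC_{\lambda_r}$ with all $\lambda_i$ in gaps, we put $|\cC|=\sum_iL(\lambda_i)/(1+|\lambda_i|)$.

\begin{lem}\label{small}
As $|\cC|\to0$, we have $\sup_{W\in K}\norm{\cC W-W}_\infty\to0$.
\end{lem}

\begin{proof}
Suppose that $|\cC^{(i)}|\to0$, $W_i\to W$ and $\cC^{(i)}W_i\to\tilde W$. We must show that $\tilde W=W$. Since $|Y(x,z_0)|\le Ce(x)$, summing \eqref{Y} over the factors gives functions $Y_i$ with $\mean{|Y_i|}\to0$ and
\[
Y_i'(x)\to f(x):=G(z_0;\tilde W^x)-G(z_0;W^x)
\]
uniformly. For each $s$, the modulus of the almost periodic function $x\mapsto\int_x^{x+s}f$ then has mean zero. So $f=0$. The identity $-2GG''+G'^2+4(W-z_0)G^2=1$ gives $\tilde W=W$.
\end{proof}

\begin{lem}\label{sum}
As $W\to W_*$ in $K$,
\[
\sum_{j\in J_+(W)}\frac{L(\mu_j)}{1+|\mu_j|}\to0 .
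\]
\end{lem}

\begin{proof}
Fix $k\in J$. The term $j=k$ tends to $0$ because $L(E_k^-)=0$. For the other terms we use the density of the spectral projection below the $k$-th gap,
\[
\Pi(W)=-\frac1{2\pi i}\oint_{\Gamma_k}G(z;W)\,dz .
\]

\emph{Step 1.} If $W,\tilde W\in K$ and $\delta=\tilde W-W$ is small enough in $L^\infty$, then
\begin{equation}\label{lip}
\sup_X\Big|\int_0^X\big(\Pi(\tilde W^x)-\Pi(W^x)\big)\,dx\Big|\le C\norm\delta_\infty .
\end{equation}
To see this, note that $\Gamma_k$ stays away from the spectrum of $W+s\delta$ for $0\le s\le1$. So the Green's function of that potential obeys $|G_s(x,y;z)|\le Ce^{-c|x-y|}$ on $\Gamma_k$. Since $\int_\R G_s(x,y;z)^2dx=\partial_zG_s(y,y;z)$,
\begin{align*}
\partial_s\int_0^XG_s(x,x;z)\,dx&=-\int_0^X\!\!\int_\R G_s(x,y;z)^2\delta(y)\,dy\,dx\\
&=-\partial_z\int_0^XG_s(y,y;z)\delta(y)\,dy+O(\norm\delta_\infty).
\end{align*}
The $z$-derivative integrates to zero over $\Gamma_k$, which proves \eqref{lip}.

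\emph{Step 2.} As $W\to W_*$,
\begin{equation}\label{mass}
\sum_{j\in J_+(W)}\frac{\rho_+(\{\mu_j\})}{1+\mu_j^2}\to0 .
\end{equation}
Indeed, by \eqref{near} and \eqref{moments}, $\xi(\cdot;W)-\xi(\cdot;W_*)\to0$ in $L^2(\R)$. The Cauchy transform of this difference is $\log(G(\cdot;W)/G(\cdot;W_*))$, so the boundary values of $h(\cdot;W)$ tend to those of $h(\cdot;W_*)$ locally in measure. The integral of $(1+\lambda^2)^{-1}$ against $\rho_++\rho_-$ equals $\Im h(i;W)$ and is continuous. By Fatou's lemma, the contribution of the absolutely continuous part is lower semicontinuous at $W_*$. At $W_*$ there is no singular part, and \eqref{mass} follows.

\emph{Step 3.} Let $\Lambda_x$ be the matrix measure of $M(\cdot;W^x)$. For $\mu$ in a gap other than the $k$-th, put $N(x)=-\frac1{2\pi i}\oint_{\Gamma_k}Y(x,z)\,dz$. Then
\[
N(x)=\int_{S_k}\frac{\nu^\top d\Lambda_x(\lambda)\,\nu}{(\lambda-\mu)^2I}\quad\text{if }\mu>E_k^+,\qquad
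N(x)=-\int_{S\setminus S_k}\frac{\nu^\top d\Lambda_x(\lambda)\,\nu}{(\lambda-\mu)^2I}\quad\text{if }\mu<E_k^- .
\]
Both $S_k$ and $S\setminus S_k$ have positive measure, since $H_{W_*}$ has purely absolutely continuous spectrum. By \eqref{refl}, $\Im M(\lambda+i0)$ is positive definite a.e.\ on $S$. Hence the integrals of $(1+\lambda^2)^{-1}d\Lambda_0$ over these two sets are positive definite matrices. They are continuous on $K$. It follows that $|N(x)|\asymp e(x)$ uniformly, and the sign of $N$ depends only on the side of the $k$-th gap on which $\mu$ lies.

Let $J'\subset J_+(W)$ be a finite set of gaps on one side of the $k$-th, and let $\cC=\prod_{j\in J'}\cC_{\mu_j}$. Each factor acts as a flip and leaves the other point masses unchanged. Let $N_\cC$ be the sum of the functions $N$ for the successive factors. By \eqref{Y}, $N_\cC'(x)=\Pi((\cC W)^x)-\Pi(W^x)$. For the $j$-th factor, $e(0)=\rho_+(\{\mu_j\})/(1+|\mu_j|)^2$. Since $\cC W$ has the same $\mu_j$ as $W$, \eqref{near} shows that $\norm{\cC W-W}_\infty\to0$ as $W\to W_*$, uniformly in $J'$. So \eqref{meane} and \eqref{lip} give
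\[
c|\cC|\le\mean{|N_\cC|}\le|N_\cC(0)|+C\norm{\cC W-W}_\infty .
\]
By \eqref{mass}, the right side tends to $0$ uniformly in $J'$.
\end{proof}

\begin{prop}\label{ap}
The solution with initial datum $W_*$ is almost periodic.
\end{prop}

\begin{proof}
The hierarchy is invariant under $t\mapsto-t$, and $W_*$ is even. By Lemma~\ref{unique}, $W_*^{-t}(x)=W_*^t(-x)$. Thus the measures $\rho_\pm$ of $W_*^{-t}$ are the measures $\rho_\mp$ of $W_*^t$.

Suppose that $W_*^t$ is tame, and let $\mu_j=\mu_j(W_*^t)$. Let $\cC^\pm_r$ be the product of the $\cC_{\mu_j}$ over $j\in J_\pm(W_*^t)$, $j\le r$. By \eqref{flip} and compactness,
\begin{equation}\label{samelimit}
\lim_{r\to\infty}\cC_r^+W_*^t=\lim_{r\to\infty}\cC_r^-W_*^{-t}.
\end{equation}
Indeed, every limit point of either sequence has the same measures. On $S$ they are those of $W_*^t$, and all the point masses in the gaps belong to $\rho_-$.

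Let $\epsilon>0$. By Lemmas~\ref{small} and~\ref{sum}, there is an open neighborhood $O$ of $W_*$ such that, if $W_*^t\in O$, all the maps $\cC_r^\pm$ are within $\epsilon$ of the identity on $K$. Apply the flow at time $s$ to \eqref{samelimit}. Since it commutes with $\cC_r^\pm$, we get
\[
\sup_{s\in\R^\infty}\norm{W_*^{s+t}-W_*^{s-t}}_\infty\le2\epsilon .
\]
By Lemma~\ref{tame} and continuity in $t_0$, this holds for every $t$ in $\mathcal T=\{t\mid W_*^t\in O\}$. By minimality, finitely many translates of $\mathcal T$ cover $\R^\infty$. The same is then true of $2\mathcal T$, which consists of $2\epsilon$-almost periods. So the translates of the solution form a totally bounded set.
\end{proof}

\section{The Widom condition and the Direct Cauchy Theorem}\label{sec:widom}

By Proposition~\ref{ap}, $K$ is a compact connected abelian group with origin $W_*$, and $t\mapsto W_*^t$ is a homomorphism with dense range. We write $dW$ for Haar measure. Each $\cC_\mu$ commutes with a dense set of translations, so it is itself the translation by some $d(\mu)\in K$. In this section we compare this group with the Abel map.

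For $\lambda$ in the $k$-th gap, define $\Theta_\lambda^\pm:K\to\T$ by $\Theta^\pm_\lambda=\frac1\pi\arg(u'+iu)$, where $(u,u')$ is a real vector spanning $\ell_\pm(\lambda;W)$. By the Bohr--van Kampen theorem,
\begin{equation}\label{char}
\Theta_\lambda^\pm=\chi_k+\eta_\lambda^\pm\mod1,
\end{equation}
with a character $\chi_k:K\to\T$ and a continuous function $\eta_\lambda^\pm:K\to\R$. The character depends only on the homotopy class. It is therefore independent of $\lambda$, and also of the sign, since $\ell_+\ne\ell_-$.

Let $\omega_k(z)$ be the harmonic measure of $S_k$ in $\Omega$. We apply the maximum principle inside and outside $\Gamma_k$, after removing a small disk around $z_0$. This gives
\begin{equation}\label{compare}
C_k^{-1}g(\lambda)\le|\omega_k(\lambda)-\omega_k(E_j^-)|\le C_k\,g(\lambda),\qquad\lambda\in(E_j^-,E_j^+),\ j\ne k .
\end{equation}
For $\mu$ in a gap, the Riesz measure of $g(\cdot,\mu)$ is the harmonic measure at $\mu$ minus $\delta_\mu$. So the continuation of $B_\mu$ from $z_0$ through $\C_+$ obeys
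\begin{equation}\label{argB}
\arg B_\mu(\lambda+i0)=\pi\big(\omega_k(\mu)-\mathbf 1_{\mu<\lambda}\big),\qquad\lambda\in(E_k^-,E_k^+)\setminus\{\mu\}.
\end{equation}

\begin{lem}\label{shift}
For $\mu$ in a gap and $k\in J$, we have $\chi_k(d(\mu))=\omega_k(\mu)$ modulo $1$.
\end{lem}

\begin{proof}
For $U=(u,u')^\top$ write $[U]=u'+iu$ and $Q(U)=\Im(u'\bar u)$. Let $z\in\overline{\C_+}\setminus(S\cup\{\mu\})$, let $U$ span $\ell_+(z;W)$, and put
\[
a(z;W)=-[T(z)U]/[U],
\]
with $T$ from \eqref{T} at $x=0$ and $\zeta=\mu$. Since $\Im m_+\ge0$, this function is continuous and nonzero. Also $a/|z|\to1$ uniformly on $K$ as $z\to-\infty$. So it has a jointly continuous logarithm, whose imaginary part tends to $0$ at $-\infty$. Let
\[
w(z)=\int_K\log a(z;W)\,dW .
\]
In the $k$-th gap, $\frac1\pi\arg a=\Theta^+_\lambda(\cC_\mu W)-\Theta^+_\lambda(W)$ modulo $1$. By \eqref{char}, connectedness of $K$ and invariance of Haar measure,
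\begin{equation}\label{Imw}
\tfrac1\pi\Im w=\chi_k(d(\mu))\mod 1
\end{equation}
there. In the same way $\Im w=0$ on $(-\infty,\uE)$, where $u$ never vanishes. By reflection, $\Re w$ extends to a harmonic function on $\Omega\setminus\{\mu\}$. We claim that
\[
v(z):=\Re w(z)-\log|z-\mu|=-g(z,\mu).
\]

The ratios $|[U]|/\norm U$ and $Q(U)/\norm U^2$ depend only on the Weyl line. So invariance of Haar measure gives, for $z\in\C_+$,
\begin{equation}\label{Rew}
\Re w=\int_K\log\frac{\norm{TU}}{\norm U}\,dW=\frac12\int_K\log\frac{Q(TU)}{Q(U)}\,dW .
\end{equation}
The matrix $T(z)/z$ and its inverse are bounded near $\infty$, so $v$ is bounded there. For $u=\psi_+(\cdot,z)$ we have $J_u=\int_x^\infty\psi u$, so $\tilde u$ in \eqref{utilde} vanishes at $z=\mu$. Hence $\norm{TU}\le C|z-\mu|^2\norm U$ near $\mu$. The reverse inequality follows from $\det T=(z-\mu)^2$. Thus $v=\log|z-\mu|+O(1)$ near $\mu$.

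Finally, let $z=\lambda+iy\in\C_+$ be near a point of $S$. Since $T(\lambda)$ is real,
\[
Q(T(z)U)=(\lambda-\mu)^2Q(U)+O(y\norm U^2),\qquad Q(U)=y\int_0^\infty|u|^2 .
\]
Also $\norm U^2/\int_0^\infty|u|^2\le C\int_0^1p(x)\,dx$, where $p$ is taken at the energy $z$. By \eqref{Rew} and \eqref{meanp}, $v\le CL(z)$. The same argument applied to the matrix $(z-\mu)^2T^{-1}$ and the vector $TU$ gives $v\ge-CL(z)$. So $v$ tends to $0$ on $S$. Then $v+g(\cdot,\mu)$ is a bounded harmonic function with zero boundary values, which proves the claim.

It follows that $e^{w}=(\mu-z)B_\mu$ on $\C_+$. Comparing \eqref{Imw} with \eqref{argB} completes the proof.
\end{proof}

\begin{lem}\label{onto}
The maps $\chi=(\chi_k):K\to\T^J$ and $D:K\to\cD(S)$ are onto.
\end{lem}

\begin{proof}
Suppose that a finite integer combination $\sum n_k\chi_k$ vanishes. By Lemma~\ref{shift}, $\sum n_k\omega_k$ is constant on each gap. Its increment across the $j$-th gap is $-n_j$, so all $n_j$ vanish. Hence $\chi$ is onto.

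Now prescribe $\mu_j$ inside the gaps, and signs $\sigma_j$, for $j\le r$. The characters $\chi_1,\dots,\chi_r$ are independent. By duality, there is a continuous homomorphism $\iota:\R^r\to K$ with $\chi_j(\iota(y))=y_j$ modulo $1$. By \eqref{char}, the map $y\mapsto(\Theta_{\mu_j}^{\sigma_j}(\iota(y)))_{j\le r}$ lifts to a bounded perturbation of the identity of $\R^r$. It has a zero by Brouwer's theorem, and at a zero the first $r$ Dirichlet data are as prescribed. The range of $D$ is thus dense, and it is compact.
\end{proof}

\begin{prop}\label{abel}
The domain $\Omega$ is a Widom domain. The Abel map $\cA:\cD(S)\to\T^J$,
\[
\cA_k(D)=\frac12\sum_{j\in J}\sigma_j\big(\omega_k(\mu_j)-\omega_k(E_j^-)\big)\mod1,
\]
obeys $\cA(D(W))=-\chi(W)$ on $K$. In particular, $\cA$ is onto and open.
\end{prop}

\begin{proof}
Fix $k$. By \eqref{near}, there are a finite set $J_0\ni k$ and $\delta>0$ such that $\chi_k(W)$ is within $\frac18$ of $0$ whenever $\mu_j(W)<E_j^-+\delta$ for $j\in J_0$. Let $J'\subset J\setminus J_0$ be finite. By Lemma~\ref{onto}, there is such a $W$ with $\sigma_j=+$ and with arbitrary $\mu_j$ inside the gaps $j\in J'$. Flipping these eigenvalues changes no $\mu_j$. So by Lemma~\ref{shift}, $\sum_{j\in J'}\omega_k(\mu_j)$ is always within $\frac14$ of an integer. By continuity, the oscillations of $\omega_k$ over the gaps $j\in J'$ add up to at most $\frac12$. Now \eqref{compare} gives \eqref{widom}, and shows that $\cA$ is continuous.

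If $W=W_*^t$ is tame, we apply $\chi_k$ to \eqref{samelimit}. Since $\omega_k$ takes integer values at gap edges, Lemma~\ref{shift} gives
\[
2\big(\chi_k(W)+\cA_k(D(W))\big)=0 .
\]
Such $W$ are dense in $K$ by Lemma~\ref{tame}. The expression in parentheses is continuous on the connected set $K$ and vanishes at $W_*$, so it vanishes identically.

A surjective homomorphism of compact groups is open. Since $D$ is continuous and onto, $\cA(O)=-\chi(D^{-1}(O))$ is open for every open $O$.
\end{proof}

It remains to derive DCT from openness. The argument uses the canonical products and the duality of Sodin--Yuditskii \cite{SY2}.

\begin{prop}\label{DCT}
DCT holds in $\Omega$.
\end{prop}

\begin{proof}
The fundamental group of $\Omega$ is freely generated by loops from $z_0$ through the individual gaps, so its characters form the group $\T^J$. Let $H^p(\alpha)$ be the part of $H^p$ with character $\alpha$. For a function which is positive on $(-\infty,\uE)$, the coordinate $\alpha_k$ is $\frac1\pi\arg f(\lambda+i0)$ in the $k$-th gap. Let $\beta_r$ and $\beta$ be the characters of $\Delta_r=\prod_{j\le r}B_{c_j}$ and of $\Delta$. By \eqref{argB} and \eqref{compare}, $\beta_r\to\beta$.

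We first record the case of finitely many poles. Let $F$ be single-valued with $\Delta_rF\in H^1$. The only pole of $F\,\partial_zg$ is at $z_0$. By the residue theorem, $F(z_0)$ is the integral of $F$ against the harmonic measure of $\{g>\epsilon\}$, for small noncritical $\epsilon$. On the boundary of this set, $|\Delta_r|\to1$ uniformly as $\epsilon\to0$. Therefore
\begin{equation}\label{finite}
|F(z_0)|\le\norm{\Delta_rF}_1,
\end{equation}
and \eqref{dct} holds if $F$ is also continuous at $S\cup\{\infty\}$.

Let $D_c=(c_j,-)_{j\in J}$. For $D\in\cD(S)$, let $D^*$ be obtained by reversing all signs, and define the continuous functions
\[
\alpha(D)=\cA(D)-\cA(D_c),\qquad\kappa(D)=\exp\Big(-\sum_j\big(g(c_j)+\sigma_jg(\mu_j)\big)\Big).
\]
Then $\alpha(D)+\alpha(D^*)=\beta$ and $\kappa(D)\kappa(D^*)=\Delta(z_0)^2$.

For every $D$ there is an $f_D\in H^2(\alpha(D))$ with $\norm{f_D}_2\le1$ and $|f_D(z_0)|^2=\kappa(D)$. To see this, suppose first that $D$ differs from $D_c$ in finitely many gaps and has no $\mu_j$ at an edge. Put
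\[
R(z)=\prod_j\frac{\mu_j-z}{c_j-z},\qquad f_D=\Big(\frac{R}{R(z_0)}\prod_jB_{\mu_j}^{\sigma_j}B_{c_j}\Big)^{1/2}.
\]
The expression under the root has no poles and only double zeros. By \eqref{argB}, the character of $f_D$ is $\alpha(D)$. On $S$ we have $|f_D|^2=R/R(z_0)$, so $\norm{f_D}_2=1$ by \eqref{dct} for $R$. Such $D$ are dense, and the general case follows by normal families.

Next we claim that
\begin{equation}\label{kernel}
|f(z_0)|^2\le\kappa(D)\norm f_2^2\qquad\text{for all }f\in H^2(\alpha(D)).
\end{equation}
We have $\beta_r-\alpha(D)\to\alpha(D^*)$. Since $\cA$ is open and onto, there are $D_r\to D^*$ with $\alpha(D_r)=\beta_r-\alpha(D)$. Applying \eqref{finite} to $ff_{D_r}/\Delta_r$ gives $|f(z_0)|^2\kappa(D_r)\le\Delta_r(z_0)^2\norm f_2^2$. In the limit we obtain \eqref{kernel}.

Now let $F$ be single-valued with $\Delta F\in H^1$. By inner-outer factorization on the universal cover, $\Delta F=f_1f_2$ with $\norm{f_i}_2^2=\oint|F|\,d\omega$. Since $\cA$ is onto, the characters of $f_1$ and $f_2$ are $\alpha(D)$ and $\alpha(D^*)$ for some $D$. So \eqref{kernel} gives $|F(z_0)|\le\oint|F|\,d\omega$. Apply this to $1+\epsilon F$ and let $\epsilon\to0$ along all complex directions. The first order terms give \eqref{dct}.
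\end{proof}

\section{The classification and an application to quasiperiodic initial data}

We now assemble the results. For the converse direction we use the Jacobi inversion theorem of Sodin--Yuditskii \cite{SY1,SY2}, in the form stated in \cite[Section 1.2]{EVY}: for a regular Widom domain with DCT and finite total gap length, $\cA:\cD(S)\to\T^J$ is a homeomorphism.

\begin{proof}[Proof of Theorem~\ref{main}]
The implication (b)$\Rightarrow$(a) is immediate.

(a)$\Rightarrow$(c). By Lemma~\ref{closure}, the closure of the orbit contains a minimal compact invariant set with the same spectrum and Lyapunov exponent as $V$. Propositions~\ref{zeroL}, \ref{abel} and~\ref{DCT} give all the conditions on $S$; they are trivial if $J=\emptyset$. Since $L=0$ on $S$, $H_V$ is reflectionless by \eqref{kotani}.

(c)$\Rightarrow$(b). We use finite gap approximation, as in \cite{SY1,BDGL}. The argument applies to any $V\in\cR(S)$. After a translation we may assume that $V$ is tame. Let $S^{(r)}$ be obtained from $S$ by filling all gaps $j>r$. Let $q_r$ be the finite gap solution with spectrum $S^{(r)}$ whose initial Dirichlet data are the first $r$ data of $V$. Its Abel map $\cA^{(r)}$ is an affine function of $t$ \cite{GH}.

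The trace formulas \cite[Section 3]{LY} express each $\hat f_n$ as a polynomial in the sums
\[
\uE^m+\sum_{j\le r}\big((E_j^-)^m+(E_j^+)^m-2\mu_j^m\big),\qquad m\le n .
\]
By \eqref{moments}, these are bounded uniformly in $r$ and $t$. The highest derivative in $\hat f_n$ is $\partial_x^{2n-2}q$, and it appears linearly with a nonzero constant coefficient. By induction and interpolation, every $\partial_x^jq_r$ is bounded uniformly in $r$ and $t$. So a subsequence converges locally uniformly to a bounded solution $q$.

Condition \eqref{refl} on $S$ is preserved by such limits \cite{K2,Re}, and the limit has no spectrum outside $S$. Its Dirichlet data $D(t)$ are the limits of those of $q_r$. At $t=0$ they are the data of $V$, so the two potentials have the same $G$. Since $V$ is tame, they also have the same $\rho_\pm$. Thus the initial datum of $q$ is $V$.

By the maximum principle, the harmonic measures of $\C\setminus S^{(r)}$ obey $\omega_k^{(r)}\le C_kg$ outside $\Gamma_k$ and $1-\omega_k^{(r)}\le C_kg$ inside, for all $r\ge k$. Hence $\omega_k^{(r)}\to\omega_k$, and by \eqref{widom}, $\cA_k^{(r)}\to\cA_k$ uniformly. It follows that $t\mapsto\cA(D(t))-\cA(D(0))$ is a homomorphism. Since $\cA$ is a homeomorphism,
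\[
q(t)=\uE+\sum_j\big(E_j^-+E_j^+-2\mu_j(t)\big)
\]
is almost periodic.

For the last assertion, the orbit closure of any element of $\cR(S)$ is now a minimal compact invariant set with $Z=S$. By Proposition~\ref{extremal} and Lemma~\ref{extunique}, all these sets contain the same $W_*$. So they coincide with $\cR(S)$. By Lemma~\ref{onto} and Proposition~\ref{abel}, $\cA\circ D$ is a homomorphism of this group onto $\T^J$. Its kernel is trivial, because $\cA$ is injective and $W_*$ is determined by its Dirichlet data.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tori}]
Apply Theorem~\ref{main} to each element of the set. For $S$ as in (c), the operators with potentials in $\cR(S)$ have purely absolutely continuous spectrum \cite{SY2,EVY}. The dimension of $\cR(S)$ is the number of gaps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qp}]
A compact invariant set containing $V$ contains its spatial hull, and hence the potentials with all phases $\theta$. Fr\"ohlich--Spencer--Wittwer \cite{FSW} proved that for large $\lambda$ and a.e.\ $\theta$, the spectrum is pure point at low energies. This contradicts Corollary~\ref{cor:tori}.
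\end{proof}

\end{document}
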